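# Repeated Games with Frequent Actions and Their Continuous-Time Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider discounted repeated games in which actions shift the mean of a noisy public signal, and let the period length tend to zero. We prove that the set of pure-strategy perfect public equilibrium payoffs converges to the equilibrium payoff set of Sannikov's continuous-time game, for every discount rate outside a countable set. The result holds for any number of players, under conditions that reduce to Sannikov's when there are two. We also identify the upper and lower joint limits in period length and discount rate at every rate, and show that exceptional rates do occur. For generic stage payoffs the theorem extends to non-Gaussian signals.

## 1 Introduction

The recursive theory of repeated games with imperfect public monitoring goes back to [2] and [8]. It was observed in [1] that letting players act more often differs from making them more patient, because a short period carries little information. Sannikov [12] formulated two-player games directly in continuous time, with actions controlling the drift of a Brownian signal. He described the set $\mathcal E(r)$ of equilibrium payoffs at discount rate $r$ by a differential equation. We refer to [4] for the model with $n$ players.

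The continuous-time game is meant to describe play with short periods. This raises the question of whether the equilibrium payoff sets $\mathcal E_\Delta(r)$ of the games with period length $\Delta$ converge to $\mathcal E(r)$. To our knowledge this has remained open, even for the partnership game of [12].

Frequent-action limits have been studied when cooperation collapses [13], with a single long-run player [7], and in principal–agent problems [11]. For two-player games, [14] gives a bound on the limit that does not depend on $r$ and becomes tight as $r\to0$. The closest work is [15], which uses weak convergence to obtain continuous-time play, with correlated actions, from discrete-time play. The main difficulty lies in the opposite direction. Discretizing a continuous-time equilibrium produces only an approximate equilibrium, whereas $\mathcal E_\Delta(r)$ consists of exact equilibrium payoffs.

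Our starting point is the method by which García, Sircar and Soner [9] construct equilibria of continuous-time mean field games. They describe discrete-time equilibria by joint laws of states and actions, pass to a weak limit among relaxed controls, and return to ordinary controls by chattering. Here the state is the vector of continuation payoffs, and the control is an action profile together with a matrix of incentives. The relaxed limit bounds $\mathcal E_\Delta(r)$ from above. For the lower bound we prove an exact form of chattering: every relaxed payoff is approximated by payoffs of exact equilibria, once the players are slightly more patient.

In Section 2 we introduce the discrete-time game and our assumptions. In Section 3 we prove the convergence theorem. Besides the method of [9], the proof uses self-generation from [2], transfers along tangent hyperplanes from [8, 12, 4], the limit argument for monotone schemes from [3], and mollification of supersolutions as in [10]. In Section 4 we exhibit an exceptional discount rate and treat non-Gaussian signals.

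**Notation.** We write $|\cdot|$ for Euclidean and Frobenius norms and $e_1,\dots,e_n$ for the standard basis of $\mathbb R^n$. A superscript $i$ denotes a coordinate of a vector or a row of a matrix. The $\liminf$ of a family of sets consists of the points whose distance to the sets tends to zero. The $\limsup$ consists of those for which this holds along a subsequence. For subsets of a compact set, both limits equal $\overline E$ exactly when there is Hausdorff convergence to $E$. If $E$ is empty, this means that the sets are eventually empty.

## 2 Repeated Games in Discrete Time

This section describes the game with period length $\Delta$ and gives two tools for constructing equilibria.

### 2.1 Game Formulation

The data are the following.

- Player $i\in\{1,\dots,n\}$ has a finite action set $A_i$, and $A=\prod_iA_i$. We let $D_i(a)$ be the set of profiles that differ from $a$ in coordinate $i$ only.
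- Expected flow payoffs are given by $g:A\to\mathbb R^n$, and $V=\operatorname{conv}g(A)$.
- The drift of the signal is $\mu:A\to\mathbb R^d$.

In period $j=0,1,\dots$ the players observe an independent public uniform random variable and choose a profile $a_j$. They then observe a signal $Y_j\sim\mathcal N(\mu(a_j)\Delta,\Delta\,\mathrm{Id})$. For a discount rate $s>0$ put
$$\delta=e^{-s\Delta},\qquad q=\frac{1-\delta}{\delta\Delta}.$$
Note that $q\to r$ as $(\Delta,s)\to(0,r)$. The payoff vector is $(1-\delta)\mathbb E\sum_j\delta^jg(a_j)$.

A strategy selects an action as a Borel function of the public history. A perfect public equilibrium (PPE) is a strategy profile that is a Nash equilibrium after every public history. We write $\mathcal E_\Delta(s)\subseteq V$ for the set of PPE payoffs.

Let $\mathbb E_a$ denote expectation over one signal under $a$, and let $\zeta=Y-\mu(a)\Delta$. If $\ell$ is the likelihood ratio of $a'\in D_i(a)$ with respect to $a$, then as $\Delta\to0$,
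$$
\begin{gathered}
\mathbb E_a\zeta=0,\qquad \mathbb E_a\zeta\zeta^\top=\Delta\,\mathrm{Id},\qquad \mathbb E_a\big[|\zeta|^2\mathbf 1_{\{|\zeta|>\eta\}}\big]=o(\Delta)\quad\text{for all }\eta>0,\\
\mathbb E_a\big|\ell-1-(\mu(a')-\mu(a))\cdot\zeta\big|^2=o(\Delta).
\end{gathered}\tag{2.1}
$$

### 2.2 Model Assumptions

**Definition 2.1.** (Enforceability) A matrix $\beta\in\mathbb R^{n\times d}$ *enforces* $a$ if
$$g^i(a')-g^i(a)+\beta^i(\mu(a')-\mu(a))\le0\qquad\text{for all } i\text{ and } a'\in D_i(a).\tag{2.2}$$
We denote the closed set of such pairs $(a,\beta)$ by $\mathcal C$.

Let $S_i(a)=\operatorname{span}\{\mu(a')-\mu(a):a'\in D_i(a)\}$.

**Assumption 2.2.**

(i) For every $a$, the sum $S_1(a)+\dots+S_n(a)$ is direct.

(ii) Either static best responses to pure profiles are unique, or for every $a$ the spaces $S_i(a)$ are mutually orthogonal.

For $n=2$ these are the standing assumptions of [12]. We do not assume a static equilibrium in pure actions, or that any payoff set has interior.

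Given $a$, let $S_0$ be the orthogonal complement of $\sum_iS_i(a)$. Let $P_0,\dots,P_n$ be the projections associated with $\mathbb R^d=S_0\oplus S_1(a)\oplus\dots\oplus S_n(a)$. The next lemma turns nearly tangential incentives into tangential ones.

**Lemma 2.3.** *There are constants $c,C>0$, depending only on the game, with the following property. Let $H\subseteq\mathbb R^n$ be a subspace and $N\in H$ a unit vector. Let $(a,\beta)\in\mathcal C$, where $\beta$ has range in $H$ and*
$$\kappa:=|N^\top\beta|(1+|\beta|)\le c.$$
*Then there are an orthogonal projection $\Pi$ of $\mathbb R^d$ and a smooth map $b$, defined near $N$ in $H$, such that $|b(N)-\beta\Pi|\le C\kappa$ and*
$$b(\nu)\text{ enforces }a\text{ and has range in }H\cap\nu^\perp.\tag{2.3}$$

*Proof.* Since $A$ is finite, there is $c_0>0$ with two properties. First, if a row of norm at most $c_0$ satisfies player $i$'s constraints in (2.2), then $a^i$ is a static best response. Second, if $a^i$ is the unique best response, then every such row satisfies them. Take $c=c_0/4$.

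It suffices to define $b$ on unit vectors and extend it homogeneously of degree zero. Let $e_i^\nu$ be the orthogonal projection of $e_i$ onto $H\cap\nu^\perp$. Then $\beta^i=\nu^i\nu^\top\beta+(e_i^\nu)^\top\beta$. Put
$$J=\{i:|e_i^N|(1+|\beta|)\le c\}.$$
For $i\in J$ we have $|\beta^i|\le2c$, so $a^i$ is a best response.

Set $\Pi=\mathrm{Id}$ in the first case of Assumption 2.2(ii), and $\Pi=\mathrm{Id}-\sum_{i\in J}P_i$ in the second. Define
$$
b(\nu)=\beta\Pi-\sum_{i=0}^nz_i(\nu)\,\nu^\top\beta\Pi P_i,\qquad
z_i(\nu)=\begin{cases}\nu,&i\in J\cup\{0\},\\ \nu-\nu^ie_i^\nu/|e_i^\nu|^2,&\text{otherwise.}\end{cases}
$$
Since $z_i\in H$ and $\nu\cdot z_i=1$, the range of $b(\nu)$ lies in $H\cap\nu^\perp$. The estimate on $b(N)$ follows from $|z_i(N)|\le1+(1+|\beta|)/c$.

Let $v\in S_i(a)$. If $i\notin J$, then $e_i\cdot z_i=0$, and so $b^iv=\beta^iv$. If $i\in J$, then $b^iv=0$ in the orthogonal case. In the other case $b^iv=(e_i^\nu)^\top\beta v$, and $|(e_i^\nu)^\top\beta|\le c_0$ for $\nu$ near $N$. Thus (2.2) holds in all cases. ∎

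### 2.3 Construction of Equilibria

**Definition 2.4.** (Generation) For $L\subseteq V$, we write $w\in\mathcal B_{\Delta,s}(L)$ if there are a profile $a$ and a Borel function $\omega$ of the signal, with values in the convex hull of finitely many points of $L$, such that
$$\mathbb E_a\omega=w+q\Delta(w-g(a)),\tag{2.4}$$
$$q\Delta\big(g^i(a')-g^i(a)\big)+\mathbb E_{a'}\omega^i-\mathbb E_a\omega^i\le0\qquad\text{for all } i\text{ and }a'\in D_i(a).\tag{2.5}$$

Equation (2.4) says that $w=(1-\delta)g(a)+\delta\,\mathbb E_a\omega$. The operator $\mathcal B_{\Delta,s}$ is monotone and maps subsets of $V$ to subsets of $V$. The following is a form of the self-generation theorem of [2].

**Lemma 2.5.** *If $L\subseteq V$ and $L\subseteq\operatorname{conv}\mathcal B_{\Delta,s}(L)$, then $L\subseteq\mathcal E_\Delta(s)$.*

*Proof.* For each $w\in\mathcal B_{\Delta,s}(L)$ fix a pair $(a,\omega)$. By hypothesis, $\omega$ is a convex combination, with Borel weights, of finitely many points of $\mathcal B_{\Delta,s}(L)$. In state $w$, play $a$ and then draw the next state publicly with these weights.

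A given point of $L$ is the mean of a finite initial lottery over states. Only countably many states are reachable from it, so the strategies are Borel. By (2.4) and boundedness, the state equals the continuation payoff. By (2.5) and the one-shot deviation principle, the profile is a PPE. ∎

## 3 Continuous-Time Payoffs as Discrete-Time Limits

We now describe the continuous-time game, introduce its relaxation, and prove the main result.

### 3.1 The Game with Brownian Monitoring

We use the weak formulation of [12, 4]. A profile consists of a filtered probability space satisfying the usual conditions, a $d$-dimensional Brownian motion $Z$ for this filtration, and a predictable $A$-valued process $\alpha$. The signal is $Y=Z+\int\mu(\alpha)\,dt$. The filtration represents public information and may include public randomization. The continuation payoff is
$$W_t=\mathbb E\Big[\int_0^\infty re^{-rh}g(\alpha_{t+h})\,dh\,\Big|\,\mathcal F_t\Big].$$

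A unilateral deviation $\alpha'$ changes the measure, on each bounded time interval, by the stochastic exponential of $\int(\mu(\alpha')-\mu(\alpha))\cdot dZ$. The profile is a PPE if at no time does a deviation raise the deviator's continuation payoff with positive probability. We let $\mathcal E(r)$ be the set of all vectors $\mathbb EW_0$ arising from PPE.

We use the following characterization from [12, 4]. The profile $\alpha$ is a PPE with continuation payoff $W$ if and only if $W$ is bounded and
$$dW_t=r(W_t-g(\alpha_t))\,dt+r\beta_t\,dZ_t+dM_t,\qquad(\alpha_t,\beta_t)\in\mathcal C\quad dt\otimes d\mathbb P\text{-a.e.},\tag{3.1}$$
for some predictable $\beta$ and some martingale $M$ orthogonal to $Z$.

**Definition 3.1.** (Generation in Continuous Time) For $L\subseteq V$, we write $w\in\mathcal B^c_\Delta(L)$ if there are a profile $a$ and, on Wiener space, a bounded predictable process $\beta$ enforcing $a$ and a stopping time $\tau\le\Delta$ such that:

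- $\mathbb P(\tau=\Delta)\ge1/2$;
- the solution of $dW=r(W-g(a))\,dt+r\beta\,dZ$ with $W_0=w$ lies, at time $\tau$, in the convex hull of finitely many points of $L$.

Here $W_t$ is a conditional average of $g(a)$ and $W_\tau$, so it stays in $V$ up to time $\tau$.

**Lemma 3.2.** *If $L\subseteq V$ and $L\subseteq\operatorname{conv}\mathcal B^c_\Delta(L)$, then $L\subseteq\mathcal E(r)$.*

*Proof.* Concatenate the pieces as in Lemma 2.5. Each lasts for time $\Delta$ with conditional probability at least $1/2$, so their durations sum to infinity. The public draws give jumps of conditional mean zero, and these form a martingale orthogonal to $Z$. The resulting process is $V$-valued and satisfies (3.1). ∎

### 3.2 Relaxed Plays & Convergence Theorem

For $\varphi\in C^2(\mathbb R^n)$ set
$$\mathcal L_r\varphi(w,a,\beta)=\varphi(w)+\nabla\varphi(w)\cdot(g(a)-w)-\frac r2\operatorname{tr}\big(\beta^\top D^2\varphi(w)\beta\big).$$

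**Definition 3.3.** (Relaxed Play) A *relaxed play* from $w_0\in V$ at rate $r$ is a probability measure $m(dw,da,d\beta)$ on $V\times\mathcal C$ such that
$$\varphi(w_0)\le\int\mathcal L_r\varphi\,dm\qquad\text{for all convex }\varphi\in C^2(\mathbb R^n).\tag{3.2}$$
A compact set $K\subseteq V$ is *viable* at rate $r$ if each of its points has a relaxed play concentrated on $K\times\mathcal C$.

Taking $\varphi=|w|^2$ gives
$$|w_0|^2\le\int\big(2w\cdot g(a)-|w|^2-r|\beta|^2\big)\,dm,\tag{3.3}$$
so $r\int|\beta|^2dm\le\max|g|^2$. For convex $\varphi$, the integrand in (3.2) is continuous and bounded above. Its integral is therefore upper semicontinuous under weak convergence.

It follows that the pairs $(w_0,m)$ form a compact convex set. Hence the closed convex hull of the union of all viable sets is viable. We denote this largest viable set by $\mathcal R(r)$.

Finally, put
$$\mathcal E(r+)=\overline{\bigcup_{s>r}\mathcal E(s)},\qquad\mathcal E(r-)=\bigcap_{s<r}\overline{\mathcal E(s)}.$$

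**Theorem 3.4.** *Under Assumption 2.2, for every $r>0$,*
$$\liminf_{(\Delta,s)\to(0,r)}\mathcal E_\Delta(s)=\mathcal E(r+),\qquad\limsup_{(\Delta,s)\to(0,r)}\mathcal E_\Delta(s)=\mathcal E(r-).$$
*For all $r$ outside a countable set, both limits equal $\overline{\mathcal E(r)}$. For these rates, $\mathcal E_\Delta(r)\to\mathcal E(r)$ in Hausdorff distance as $\Delta\to0$.*

The proof has four steps. Step 1 shows that continuous-time equilibria, and limits of discrete-time equilibria, give relaxed plays. Step 2 reduces the converse to the affine hull of the relaxed payoff set. Step 3 builds candidate self-generating sets and derives an inequality on the boundary of their limit. Step 4 tests relaxed plays against this inequality.

Throughout, fix sequences $\Delta_k\to0$ and $s_k\to r$. We often omit the index $k$.

**Step 1 (Relaxed Limits).**

**Lemma 3.5.** *We have $\mathcal E(r)\subseteq\mathcal R(r)$ and $\limsup_k\mathcal E_{\Delta_k}(s_k)\subseteq\mathcal R(r)$.*

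*Proof.* Take a continuous-time PPE, and let $K$ be the closure of the union of the supports of the variables $W_t$. Apply Itô's formula to $e^{-rh}\varphi(W_{t+h})$ with $\varphi$ convex. The second-order and jump terms coming from $M$ are nonnegative, so
$$\varphi(W_t)\le\mathbb E\Big[\int_0^\infty re^{-rh}\mathcal L_r\varphi(W_{t+h},\alpha_{t+h},\beta_{t+h})\,dh\,\Big|\,\mathcal F_t\Big].$$
Let $w$ be in the support of $W_t$, and condition on $\{|W_t-w|<\varepsilon\}$. By Jensen's inequality, the discounted occupation measure is a relaxed play in $K$ from a point within $\varepsilon$ of $w$. By compactness, $K$ is viable. Since $\mathcal R(r)$ is convex and closed, it contains $\mathbb EW_0$.

Now let $K=\limsup_k\mathcal E_{\Delta_k}(s_k)$ and $w_0\in K$. Along a subsequence, choose PPE whose payoffs tend to $w_0$. Let $W_j$ be the continuation payoff after the public draw of period $j$, and let $\mathbb E_j$ be the conditional expectation at that moment. Then $W_j\in\mathcal E_\Delta(s)$ and
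$$\overline W_j:=\mathbb E_jW_{j+1}=W_j+q\Delta(W_j-g(a_j)).$$
Choose $\eta=\eta_k\to0$ so slowly that $\mathbb E_a[|\zeta|^2\mathbf 1_{\{|\zeta|>\eta^2\}}]=o(\Delta)$ for all $a$. Define
$$\xi_j=W_{j+1}-\overline W_j,\quad\sigma_j^2=\mathbb E_j|\xi_j|^2,\quad\tilde\xi_j=\xi_j\mathbf 1_{\{|\xi_j|\le\eta\}},\quad\beta_j=\frac{\mathbb E_j[\tilde\xi_j\zeta_j^\top]}{q\Delta},$$
and let $m_k=(1-\delta)\sum_j\delta^j\operatorname{Law}(W_j,a_j,\beta_j)$. The $o(1)$ terms below are deterministic and uniform in $j$.

For convex $\varphi$ put $R_j=\mathbb E_j\varphi(W_{j+1})-\varphi(\overline W_j)$. Telescoping, convexity and the identity $\delta q\Delta=1-\delta$ give
$$\varphi(\mathbb EW_0)\le\sum_j\delta^j\,\mathbb E\Big[(1-\delta)\big(\varphi(W_j)+\nabla\varphi(W_j)\cdot(g(a_j)-W_j)\big)-\delta R_j\Big].\tag{3.4}$$
With $\varphi=|w|^2$, this shows that $\sum_j\delta^j\mathbb E\sigma_j^2$ is bounded in $k$. Bessel's inequality gives $\mathbb E_j\tilde\xi_j\tilde\xi_j^\top\ge q^2\Delta\,\beta_j\beta_j^\top$. Hence $\int|\beta|^2dm_k$ is bounded as well.

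The first-order Taylor remainder of a convex function is nonnegative. Discarding it on $\{|\xi_j|>\eta\}$, we obtain
$$R_j\ge\frac{q^2\Delta}2\operatorname{tr}\big(\beta_j^\top D^2\varphi(W_j)\beta_j\big)-o(1)\sigma_j^2.$$
Thus (3.4) yields $\varphi(w_0)\le\int\mathcal L_r\varphi\,dm_k+o(1)$.

It remains to check incentives. For $a'\in D_i(a_j)$, the equilibrium condition is
$$q\Delta(g^i(a')-g^i(a_j))+\mathbb E_j[\xi_j^i(\ell-1)]\le0.$$
On $\{|\xi_j|>\eta,\ |\zeta_j|\le\eta^2\}$ we have $|\zeta_j|\le\eta|\xi_j|$. With $v=\mu(a')-\mu(a_j)$, the Cauchy–Schwarz inequality and (2.1) therefore give
$$\big|\mathbb E_j[\xi_j^i(\ell-1)]-q\Delta\,\beta_j^iv\big|\le\sigma_j\,o(\sqrt\Delta)+|v|\eta\,\sigma_j^2\le o(1)(\Delta+\sigma_j^2).$$
So the $m_k$-integral of the largest violation of (2.2) tends to zero.

The measures $m_k$ are tight. Any weak limit is concentrated on $K\times\mathcal C$ and satisfies (3.2). Hence $K$ is viable. ∎

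**Step 2 (The Affine Hull).** Fix $r'>r$, and from now on let $K=\mathcal R(r')$. Our aim is the exact chattering statement
$$K\subseteq\overline{\mathcal E(r)}\qquad\text{and}\qquad K\subseteq\liminf_k\mathcal E_{\Delta_k}(s_k).\tag{3.5}$$
We may assume that $K$ is nonempty. After subtracting a constant vector from $g$, we may also assume that $0$ is in its relative interior. Put $H=\operatorname{span}K$ and
$$\mathcal C_H=\{(a,\beta)\in\mathcal C:\ g(a)\in H,\ \operatorname{range}\beta\subseteq H\}.$$

**Lemma 3.6.** *Every relaxed play at rate $r'$ that is concentrated on $K\times\mathcal C$ is concentrated on $K\times\mathcal C_H$.*

*Proof.* Taking $\varphi=\operatorname{dist}(\cdot,H)^2$ in (3.2) shows that $\beta$ has range in $H$ almost surely. Suppose that such a $\beta$ enforces a profile $a$ with $g(a)\notin H$. We shall enlarge $K$.

Let $H'=H+\mathbb Rg(a)$, and let $N\in H'$ be the unit normal to $H$ with $N\cdot g(a)>0$. Since $N^\top\beta=0$, Lemma 2.3 applies in $H'$ and gives a map $b$. Choose a simplex in $K$ that contains the closed ball of some radius $\rho>0$ about $0$ in $H$. Writing $w_H$ for the projection of $w$ onto $H$, set
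$$\psi(w)=N\cdot w+\varepsilon(|w_H|^2-\rho^2),\qquad K'=\{w\in H':N\cdot w\ge0,\ \psi(w)\le0\}.$$
On $K'$ we have $\nabla\psi=N+O(\varepsilon)$. For small $\varepsilon>0$ and $W_0\in K'$, solve
$$dW=r'(W-g(a))\,dt+r'b(\nabla\psi(W))\,dZ.$$
The process $\psi(W)$ has no martingale part, and on $K'$ its drift is $-r'N\cdot g(a)+O(\varepsilon)<0$. Thus $W$ stays in $K'$ until a bounded time $\tau$ at which it reaches $H$, and $W_\tau$ lies in the simplex. In particular $W_0\in V$, since it is an average of $g(a)$ and $W_\tau$.

Let $\lambda_l$ be the barycentric coordinates of the simplex, and let $m_l$ be relaxed plays in $K$ from its vertices. Add the measure $\sum_l\mathbb E[e^{-r'\tau}\lambda_l(W_\tau)]\,m_l$ to the occupation measure of $(W,a,b(\nabla\psi(W)))$ on $[0,\tau]$ with weight $r'e^{-r't}$. By Itô's formula and convexity, the sum is a relaxed play from $W_0$. So $K\cup K'$ is viable. This contradicts the maximality of $K$, because $\varepsilon\rho^2N\in K'\setminus H$. ∎

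If $H=\{0\}$, the lemma gives a static equilibrium with payoff $0$, and (3.5) follows. We therefore assume $\dim H\ge1$. From now on, interiors, boundaries and derivatives are taken in $H$.

**Step 3 (A Boundary Inequality).** We treat the two inclusions in (3.5) together. Let $\mathcal B_k$ stand either for $\mathcal B_{\Delta_k,s_k}$ for all $k$, or for $\mathcal B^c_{\Delta_k}$ for all $k$.

Fix $\theta_0\in(r/r',1)$. Let $L_k$ be the intersection of all convex sets $L\subseteq H\cap V$ that contain both $\theta_0K$ and $H\cap\mathcal B_k(L)$. The set $H\cap V$ is one of them. By monotonicity of $\mathcal B_k$ and minimality,
$$L_k=\operatorname{conv}\big(\theta_0K\cup(H\cap\mathcal B_k(L_k))\big).\tag{3.6}$$
Pass to a subsequence along which $\overline{L_k}$ converges in Hausdorff distance to a compact convex set $L\supseteq\theta_0K$. By convexity, each compact subset of $\operatorname{int}L$ lies in $\operatorname{int}L_k$ for large $k$.

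**Lemma 3.7.** *Let $y\in\partial L$, let $N\in H$ be a unit vector, and let $Q$ be a positive semidefinite operator on $H$ with $QN=0$. Put*
$$\psi(w)=N\cdot(w-y)+\tfrac12(w-y)^\top Q(w-y).$$
*Suppose that all $w\ne y$ near $y$ with $\psi(w)\le0$ lie in $\operatorname{int}L$. If $g(a)\in H$ and $b$ is a smooth map satisfying (2.3) near $N$, then*
$$N\cdot(g(a)-y)\le\frac r2\operatorname{tr}\big(b(N)^\top Q\,b(N)\big).\tag{3.7}$$

*Proof.* Suppose that (3.7) fails, and write $b_w=b(\nabla\psi(w))$. There are $\gamma>0$ and a closed ball $U\subseteq H$ about $y$, of radius $\rho$, on which the hypothesis on $\psi$ holds and
$$q\,\nabla\psi(w)\cdot(w'-g(a))+\frac{q^2}2\operatorname{tr}(b_w^\top Qb_w)\le-2\gamma\tag{3.8}$$
for all $w,w'\in U$ and all $q$ near $r$.

Let $\lambda_k=\inf\{\psi(w):w\in U\setminus L_k\}$. Since $y\in\partial L$, we have $\limsup\lambda_k\le0$. Choose $x_k\in U\setminus L_k$ with $\psi(x_k)<\lambda_k+\Delta_k^2$. A cluster point of $(x_k)$ satisfies $\psi\le0$ and is not interior to $L$. Therefore $x_k\to y$.

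By the definition of $\lambda_k$, for large $k$ the compact set
$$T_k=\{w\in H:|w-y|\le3\rho/4,\ \psi(w)\le\psi(x_k)-\gamma\Delta_k\}$$
lies in $\operatorname{int}L_k$. Any compact subset of $\operatorname{int}L_k$ is contained in the convex hull of finitely many points of $L_k$. We show that $x_k\in\mathcal B_k(L_k)$ for large $k$, which contradicts (3.6).

*Continuous time.* Solve $dW=r(W-g(a))\,dt+rb_W\,dZ$ from $x_k$. Let $\tau$ be the minimum of $\Delta$ and the first time that $|W-y|=\rho/2$. Then $\mathbb P(\tau=\Delta)\to1$. By (2.3) and (3.8), $\psi(W_\tau)\le\psi(x_k)-2\gamma\tau$.

If $\tau=\Delta$, then $W_\tau\in T_k$. Otherwise $W_\tau$ lies in $\{|w-y|=\rho/2,\ \psi(w)\le\psi(x_k)\}$. Since $\psi(x_k)\to0$, this set lies in a fixed compact subset of $\operatorname{int}L$ for large $k$. Hence $x_k\in\mathcal B_k(L_k)$.

*Discrete time.* Realize $\zeta$ as the endpoint $Z_\Delta$ of a Brownian motion. Solve
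$$dX=q(x_k-g(a))\,dt+q\mathbf 1_{\{t<\tau\}}b_X\,dZ,\qquad X_0=x_k,$$
where $\tau$ is defined as before with $X$ in place of $W$. By (2.3) and (3.8), $X_\Delta$ lies in the compact convex set
$$\{w\in H:|w-y|\le2\rho/3,\ \psi(w)\le\psi(x_k)-2\gamma\Delta\}.$$
So does a version of $\omega_0=\mathbb E[X_\Delta\mid Z_\Delta]$. This function of the signal satisfies (2.4) with $w=x_k$.

Let $a'\in D_i(a)$ and $v=\mu(a')-\mu(a)$, and let $\mathbb P'$ be the measure under which $Z$ has drift $v$. Its density is a function of $Z_\Delta$. Therefore
$$\mathbb E_{a'}\omega_0^i-\mathbb E_a\omega_0^i=q\,\mathbb E'\!\int_0^\tau b_X^iv\,dt\le-q\big(g^i(a')-g^i(a)\big)\mathbb E'\tau.$$
An eighth-moment bound gives $\mathbb P'(\tau<\Delta)=O(\Delta^4)$. Hence $\omega_0$ violates (2.5) by at most $O(\Delta^5)$.

To remove this error, let $\bar e_l$ be the projection of $e_l$ onto $H$ and put
$$\omega=\omega_0+\Delta^2\sum_{l=1}^n(\chi_l-\mathbb E_a\chi_l)\,\bar e_l,\qquad\chi_l=\exp(-|P_l\zeta|^2/\Delta).\tag{3.9}$$
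Then $\omega$ takes values in $T_k$ for large $k$ and still satisfies (2.4).

If $v=0$ or $\bar e_i=0$, then $\mathbb E_{a'}\omega^i=\mathbb E_a\omega^i$, and (2.3) gives $g^i(a')\le g^i(a)$. So (2.5) holds. Otherwise, the deviation leaves the law of $\chi_l$ unchanged for $l\ne i$, because $P_lv=0$. A Gaussian integration gives
$$\mathbb E_{a'}\chi_i=\exp\big(-\Delta\,v^\top(\mathrm{Id}+2P_iP_i^\top)^{-1}v\big)\,\mathbb E_a\chi_i,$$
where $\mathbb E_a\chi_i>0$ does not depend on $\Delta$. The correction thus lowers the left side of (2.5) by at least a positive multiple of $\Delta^3$. So (2.5) holds for large $k$. ∎

**Step 4 (Comparison).** Let $u$ be the signed distance function of $L$,
$$u(x)=\max_{\nu\in H,\,|\nu|=1}\Big(\nu\cdot x-\max_{w\in L}\nu\cdot w\Big).$$
It is convex and $1$-Lipschitz, and $\operatorname{int}L=\{u<0\}$. By Theorem A.1 it has a second-order Taylor expansion almost everywhere. We first extend (3.7) to incentives that are not tangential.

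**Lemma 3.8.** *There is a constant $C_1$ such that, for almost every $x\in\operatorname{int}L$ and all $(a,\beta)\in\mathcal C_H$,*
$$\nabla u\cdot(g(a)-x)+u\le\frac r2\operatorname{tr}(\beta^\top D^2u\,\beta)+\frac{C_1}{|u|}\,|\nabla u^\top\beta|\,(1+|\beta|).\tag{3.10}$$

*Proof.* Let $u$ have a Taylor expansion at $x$, with gradient $N$ and Hessian $\Gamma\ge0$, and put $\varepsilon=-u(x)$. The maximizer in the definition of $u(x)$ must be $N$. Thus $|N|=1$ and $u(x+tN)=u(x)+t$ for $t\ge0$. It follows that $\Gamma N=0$ and $y:=x+\varepsilon N\in\partial L$. The left side of (3.10) equals $N\cdot(g(a)-y)$.

The operator $Q_0=\Gamma(\mathrm{Id}+\varepsilon\Gamma)^{-1}$ satisfies
$$\xi^\top Q_0\xi=\min_{z\in H}\big(z^\top\Gamma z+\varepsilon^{-1}|\xi-z|^2\big),\tag{3.11}$$
with minimizer $z=(\mathrm{Id}+\varepsilon\Gamma)^{-1}\xi$. If $\xi\perp N$, then $z\perp N$. The Lipschitz property therefore gives, as $(\xi,t)\to0$ with $\xi\perp N$,
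$$u(y+\xi+tN)\le u(x+z)+|(\varepsilon+t)N+\xi-z|\le t+\tfrac12\xi^\top Q_0\xi+o(|\xi|^2).$$
So Lemma 3.7 applies with $Q=Q_0+\eta(\mathrm{Id}-NN^\top)$ for every $\eta>0$. Letting $\eta\to0$ gives (3.7) with $Q=Q_0$.

Let $\kappa=|N^\top\beta|(1+|\beta|)$. If $\kappa\le c$, take $b$ and $\Pi$ from Lemma 2.3. Apply (3.11) to each column of $b(N)$, with $z$ the corresponding column of $\beta\Pi$. This yields
$$\operatorname{tr}\big(b(N)^\top Q_0b(N)\big)\le\operatorname{tr}(\Pi\beta^\top\Gamma\beta\Pi)+\frac{C^2\kappa^2}\varepsilon\le\operatorname{tr}(\beta^\top\Gamma\beta)+\frac{C^2c\,\kappa}\varepsilon,$$
and (3.10) follows. If $\kappa>c$, the left side of (3.10) is at most $\operatorname{diam}V\le(\operatorname{diam}V)^2\kappa/(c\varepsilon)$, and (3.10) holds again. ∎

**Lemma 3.9.** *We have $K\subseteq L$.*

*Proof.* Let $\theta$ be the largest number in $[\theta_0,1]$ with $\theta K\subseteq L$, and suppose that $\theta<1$. Put $\rho_0=-u(0)>0$. For $\vartheta\in(r/r',\theta)$ let
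$$\varepsilon=-\max_{w\in K}u(\vartheta w).$$
Convexity gives $\varepsilon>0$, and the maximality of $\theta$ gives $\varepsilon\to0$ as $\vartheta\uparrow\theta$. Fix $\vartheta$ so that $c_1:=(1-\vartheta)\rho_0-\varepsilon>0$.

Let $f(w)=-u(\vartheta w)-\varepsilon$. Then $f\ge0$ on $K$, and $f(w_0)=0$ for some $w_0\in K$. For $p>0$ the function $\varphi=e^{-pf}$ is convex.

Consider the open set $O=\{w:u(\vartheta w)<-\varepsilon/2\}\supseteq K$. At almost every $w\in O$, write $x=\vartheta w$ and $N=\nabla u(x)$. For $(a,\beta)\in\mathcal C_H$,
$$\frac{\mathcal L_{r'}\varphi}\varphi=1+p\vartheta\Big[N\cdot(g(a)-x)-\frac{r'\vartheta}2\big(\operatorname{tr}(\beta^\top D^2u\,\beta)+p|N^\top\beta|^2\big)\Big]-p(1-\vartheta)\,N\cdot x.$$
We have $r'\vartheta>r$, and convexity gives $N\cdot x\ge u(x)+\rho_0$. Using (3.10), we obtain
$$
\begin{aligned}
\frac{\mathcal L_{r'}\varphi}\varphi&\le1-p\big(u(x)+(1-\vartheta)\rho_0\big)+p\vartheta\Big[\frac{2C_1}\varepsilon|N^\top\beta|(1+|\beta|)-\frac{rp}2|N^\top\beta|^2\Big]\\
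&\le1+pf(w)-pc_1+C_2(1+|\beta|)^2,
\end{aligned}
$$
where $C_2=2C_1^2/(r\varepsilon^2)$ does not depend on $p$. Thus, almost everywhere in $O$,
$$\mathcal L_{r'}\varphi\le F_p:=e^{-pf}\big(1+pf-pc_1+C_2(1+|\beta|)^2\big).$$

Let $\varphi_l$ be mollifications of $\varphi$ in $H$, extended to $\mathbb R^n$ by orthogonal projection. They are smooth and convex. By Theorem A.1, $D^2\varphi_l$ dominates the mollification of the pointwise Hessian of $\varphi$. Since $\nabla\varphi$ is locally bounded and $f$ is continuous, it follows that
$$\mathcal L_{r'}\varphi_l\le F_p+o(1)(1+|\beta|)^2\qquad\text{uniformly on }K\times\mathcal C_H\text{ as }l\to\infty.$$
Let $m$ be a relaxed play in $K$ from $w_0$ at rate $r'$. By Lemma 3.6, (3.2) and (3.3), letting $l\to\infty$ gives
$$1=\varphi(w_0)\le\int F_p\,dm.$$

On $K$ we have $F_p^+\le1+C_2(1+|\beta|)^2$, which is $m$-integrable. Moreover $F_p^+\to0$ pointwise as $p\to\infty$. Where $f>0$ this follows from the exponential factor, and where $f=0$ it follows from the term $-pc_1$. Dominated convergence gives $1\le0$, a contradiction. ∎

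*Proof of Theorem 3.4.* We first complete the proof of (3.5). Lemma 3.9 holds for every subsequential limit $L$. Hence every compact subset of $\operatorname{int}K$ lies in $\operatorname{int}L_k$ for all large $k$. In particular this is true of $\theta_0K$.

Put $G_k=\operatorname{conv}(H\cap\mathcal B_k(L_k))$. In every direction of $H$, the support function of $\theta_0K$ is strictly smaller than that of $L_k$. By (3.6), the sets $G_k$ and $L_k$ therefore have the same support function, and hence the same interior. So $\theta_0K\subseteq G_k$, and (3.6) gives $L_k=G_k$. By Lemma 2.5 or Lemma 3.2, $L_k$ consists of exact equilibrium payoffs. Since $\operatorname{int}K$ is dense in $K$, (3.5) follows.

Together with Lemma 3.5, this gives
$$\overline{\mathcal E(r')}\subseteq\mathcal R(r')\subseteq\overline{\mathcal E(r)}\subseteq\mathcal R(r)\qquad\text{whenever }r<r'.\tag{3.12}$$
We may thus replace $\mathcal E$ by $\mathcal R$ in the definitions of $\mathcal E(r\pm)$. The sequences $(\Delta_k,s_k)$ were arbitrary. By (3.5) the lower limit in the theorem contains $\mathcal E(r+)$, and by Lemma 3.5 the upper limit is contained in $\mathcal E(r-)$.

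For the reverse inclusions, first take $s_k\downarrow r$ strictly. By Lemma 3.5 at rate $s_k$, we can choose $\Delta_k<1/k$ such that $\mathcal E_{\Delta_k}(s_k)$ lies within $1/k$ of $\mathcal R(s_k)\subseteq\mathcal E(r+)$. Hence the lower limit equals $\mathcal E(r+)$.

Next take $w\in\mathcal E(r-)$ and $s_k\uparrow r$ strictly. Apply (3.5) to the rate $s_k$ and any larger rate below $r$. We can then choose $\Delta_k<1/k$ with $\operatorname{dist}(w,\mathcal E_{\Delta_k}(s_k))<1/k$. Hence the upper limit equals $\mathcal E(r-)$.

Finally, in each rational direction the support function of $\mathcal R(r)$ is a monotone function of $r$, with the value $-\infty$ allowed. Outside a countable set of rates, all these functions are continuous. At such rates $\mathcal E(r+)=\mathcal E(r-)$, and by (3.12) both sets equal $\overline{\mathcal E(r)}$. ∎

## 4 Partnerships and General Signals

We now show that the exceptional set in Theorem 3.4 can be nonempty. We then remove the assumption of Gaussian signals.

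### 4.1 An Exceptional Discount Rate

Consider the noisy partnership of [12]. Here $A_1=A_2=\{0,1\}$, $\mu(a)=a$, and
$$g(0,0)=(0,0),\quad g(1,0)=(-1,4),\quad g(0,1)=(4,-1),\quad g(1,1)=(2,2).$$
Assumption 2.2 holds.

**Proposition 4.1.** *There is $r^*\in(0,50]$ such that $\mathcal E(r^*+)=\{0\}$, while $\mathcal E(r^*-)$ contains a point of norm at least $r^*/10$. Thus $\mathcal E_\Delta(s)$ has no limit as $(\Delta,s)\to(0,r^*)$.*

*Proof.* The set $\mathcal R(r)$ contains the static equilibrium payoff $0$. Let $R(r)\le5$ be the largest norm of its points. By (3.12), $R$ is nonincreasing.

If $\beta$ enforces $a\ne(0,0)$, then $|\beta|\ge1$, because a player who works gains at least $1$ by shirking. Applying (3.3) at a point of largest norm gives
$$R(r)^2\le(10R(r)-r)\;m\big(a\ne(0,0)\big).$$
So either $R(r)=0$ or $R(r)>r/10$.

By the folk theorem of [4], each interior feasible payoff of this game with positive coordinates belongs to $\mathcal E(r)$ for small $r$. Hence $r^*=\sup\{r:R(r)>0\}$ lies in $(0,50]$. The claims follow because the sets $\mathcal R(r)$ are compact and nested. ∎

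### 4.2 Non-Gaussian Signals

Let the signal now take values in any Polish space, with mutually absolutely continuous laws depending on $\Delta$ and $a$. Assume that for each $\Delta$ and $a$ there is an $\mathbb R^d$-valued statistic $\zeta$ of the signal such that (2.1) holds.

One example is a vector of independent signs with means $\mu(a)\sqrt\Delta$. Another is $Y=\tilde\mu(a)\Delta+\sqrt\Delta\,\epsilon$, where $\epsilon$ has independent standard logistic coordinates. In that case (2.1) holds with $\mu=\tilde\mu/\sqrt3$, since the Fisher information of the logistic law is $1/3$. The role of this quantity in agency problems was identified in [11].

**Theorem 4.2.** *Suppose that (2.1) and Assumption 2.2(i) hold. Suppose also that static best responses are unique, and that every enforceable profile can be enforced with strict inequalities in (2.2). Then all conclusions of Theorem 3.4 hold. For fixed $\mu$, the last two hypotheses hold for all $g$ outside a finite union of hyperplanes.*

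*Proof.* Step 1 used only (2.1). The Gaussian law entered only in the discrete-time part of Lemma 3.7, which we now replace, keeping its notation.

Let $\hat\beta$ enforce $a$ strictly. With $e_i^N$ as in Lemma 2.3, put
$$\beta=b(N)+\varepsilon\sum_{i:\,e_i^N\ne0}\frac{e_i^N}{|e_i^N|^2}\big(\hat\beta^i-b^i(N)\big)P_i.$$
Its range lies in $H\cap N^\perp$. If $e_i^N\ne0$, then $\beta^i=(1-\varepsilon)b^i(N)+\varepsilon\hat\beta^i$ on $S_i(a)$. If $e_i^N=0$, then $\beta^i=b^i(N)=0$, so $a^i$ is the unique best response. Thus $\beta$ enforces $a$ strictly for $\varepsilon\in(0,1)$. By (3.8), we can fix $\varepsilon$ so small that
$$rN\cdot(y-g(a))+\frac{r^2}2\operatorname{tr}(\beta^\top Q\beta)<-\gamma.$$

Take $\eta_k$ as in Step 1. Let $\tilde\zeta$ be $\zeta\mathbf 1_{\{|\zeta|\le\eta_k\}}$ minus its mean under $a$, and set
$$X=x_k+q\Delta(x_k-g(a))+q\beta\tilde\zeta,\qquad\omega=X-\big(\psi(X)-\mathbb E_a\psi(X)\big)N.$$
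Then (2.4) holds, and $\omega\to y$ uniformly. Since $\psi(w+tN)=\psi(w)+t$, we have
$$\psi(\omega)=\mathbb E_a\psi(X)\le\psi(x_k)-\gamma\Delta$$
for large $k$. So $\omega$ takes values in $T_k$.

We have $\nabla\psi(\mathbb E_aX)^\top\beta\to0$ and $|\tilde\zeta|\le2\eta_k$. Hence $\psi(X)-\mathbb E_a\psi(X)$ has $L^2$ norm $o(\sqrt\Delta)$, and so does $\tilde\zeta-\zeta$. By (2.1),
$$\mathbb E_{a'}\omega^i-\mathbb E_a\omega^i=q\Delta\,\beta^i(\mu(a')-\mu(a))+o(\Delta).$$
Strict enforcement now gives (2.5) for large $k$, as required.

For the last assertion, ties between best responses occur only on finitely many hyperplanes. Suppose that player $i$'s constraints at $a$ are feasible but not strictly feasible. By linear programming duality, $\sum_{a'}\lambda_{a'}g^i(a')=g^i(a)$ at some vertex $\lambda$ of the polytope of probability vectors on $D_i(a)$ with $\sum_{a'}\lambda_{a'}\mu(a')=\mu(a)$. There are finitely many such vertices. ∎

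## 5 Conclusion

We have shown that equilibrium payoff sets of repeated games with frequent actions converge to those of the continuous-time game at all but countably many discount rates. At the remaining rates, which do occur, the upper and lower joint limits are the one-sided limits of $\mathcal E$. For generic payoffs, the limit is the same for all signals satisfying (2.1). In particular, solving the discrete-time game is a consistent way to approximate $\mathcal E(r)$ with three or more players, where the differential equation of [12] is not available.

The theorem does not determine the limit along $s\equiv r$ at an exceptional rate. Privately mixed strategies, Poisson signals and games without identifiability are also outside its scope.

## Appendix A: Second Derivatives of Convex Functions

Step 4 uses Alexandrov's theorem in the following form; see [6, Sections 6.3 and 6.4].

**Theorem A.1.** *Let $\varphi$ be a finite convex function on a Euclidean space. Its distributional Hessian is a Radon measure with values in the positive semidefinite matrices. At almost every point, $\varphi$ has a second-order Taylor expansion whose Hessian is the density of the absolutely continuous part of this measure.*

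## References

[1] D. Abreu, P. Milgrom and D. Pearce. Information and timing in repeated partnerships. *Econometrica* 59 (1991), 1713–1733.

[2] D. Abreu, D. Pearce and E. Stacchetti. Toward a theory of discounted repeated games with imperfect monitoring. *Econometrica* 58 (1990), 1041–1063.

[3] G. Barles and P. E. Souganidis. Convergence of approximation schemes for fully nonlinear second order equations. *Asymptotic Analysis* 4 (1991), 271–283.

[4] B. Bernard and C. Frei. The folk theorem with imperfect public information in continuous time. *Theoretical Economics* 11 (2016), 411–453.

[6] L. C. Evans and R. F. Gariepy. *Measure Theory and Fine Properties of Functions.* CRC Press, 1992.

[7] D. Fudenberg and D. K. Levine. Repeated games with frequent signals. *Quarterly Journal of Economics* 124 (2009), 233–265.

[8] D. Fudenberg, D. K. Levine and E. Maskin. The folk theorem with imperfect public information. *Econometrica* 62 (1994), 997–1039.

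[9] N. García, R. Sircar and H. M. Soner. Mean field games of control and cryptocurrency mining. arXiv:2504.15526, 2025.

[10] N. V. Krylov. On the rate of convergence of finite-difference approximations for Bellman's equations with variable coefficients. *Probability Theory and Related Fields* 117 (2000), 1–16.

[11] T. Sadzik and E. Stacchetti. Agency models with frequent actions. *Econometrica* 83 (2015), 193–237.

[12] Y. Sannikov. Games with imperfectly observable actions in continuous time. *Econometrica* 75 (2007), 1285–1329.

[13] Y. Sannikov and A. Skrzypacz. Impossibility of collusion under imperfect monitoring with flexible production. *American Economic Review* 97 (2007), 1794–1823.

[14] Y. Sannikov and A. Skrzypacz. The role of information in repeated games with frequent actions. *Econometrica* 78 (2010), 847–882.

[15] M. Staudigl and J.-H. Steg. On repeated games with imperfect public monitoring: from discrete to continuous time. *Journal of Dynamics and Games* 4 (2017), 1–23.
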